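\documentclass[11pt,reqno]{article}
\usepackage[text={155mm,240mm},centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{convention}{Convention}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\hb}{[\![\hbar]\!]}
\DeclareMathOperator{\HP}{HP}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
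\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{Kontsevich quantization, elliptic algebras, and Hochschild cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute Kontsevich's quantization of all the elliptic Poisson brackets $q_{n,k}$ of Feigin and Odesskii. It is the elliptic algebra $Q_{n,k}$, with the same generators, the same curve, and translation parameter exactly $\hbar$. This confirms an expectation stated by Kontsevich in 2001. We deduce a closed formula for the quantization of every unimodular quadratic bracket in three variables. We also determine the center of a very general elliptic algebra and, when $\gcd(n,k+1)=1$, its Hochschild cohomology.
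\end{abstract}

\section{Introduction}\label{sect:intro}

This paper has two aims. The first is to sum Kontsevich's quantization formula for the elliptic Poisson brackets. The second is to use the answer to find the center and the Hochschild cohomology of the elliptic algebras.

Let $A=\C[x_0,\dots,x_{n-1}]$ be the coordinate ring of a vector space $V$, and let $\pi$ be a quadratic Poisson bracket on $A$. Kontsevich's star product \cite{K03} for $\hbar\pi$ preserves degrees, and makes $A_\hbar:=\bigoplus_dA_d\hb$ a quadratic algebra. Much is known about this algebra in the abstract. If $\pi$ is unimodular, then $A_\hbar$ is Calabi--Yau by Dolgushev \cite{Dol}. Chen, Chen, Eshmatov and Yang \cite{CCEY} identified its Hochschild cohomology, and that of its Koszul dual, with Poisson cohomology as Batalin--Vilkovisky algebras. But these theorems do not say \emph{which} algebra $A_\hbar$ is. Its relations are infinite sums over graphs, whose weights involve multiple zeta values \cite{BPP}.

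Kontsevich raised this problem in \cite[\S2.3]{K01}. For the Sklyanin brackets he expected the classical and quantum parameters to be related through an elliptic function. He also asked whether the quantization map is entire, and whether its inverse is given by periods.

The Sklyanin brackets are the case $k=1$ of the following family \cite{OF}. Fix coprime integers $n,k$ with $1\le k\le n-2$, a point $\eta$ of the upper half-plane, and the lattice $\Lambda=\Z+\Z\eta$. Let $\theta_\alpha$, $\alpha\in\Z/n$, be the standard theta functions of order $n$ (see \S\ref{sect:pre}). The \emph{elliptic algebra} $Q_{n,k}(\eta,\tau)$ has generators $x_i$, $i\in\Z/n$, and relations
\begin{equation}\label{eq:rel}
\sum_{r\in\Z/n}\frac{\theta_{j-i+(k-1)r}(0)}{\theta_{j-i-r}(-\tau)\,\theta_{kr}(\tau)}\;x_{j-r}\,x_{i+r}=0,
\qquad i,j\in\Z/n .
\end{equation}
As $\tau\to0$ it degenerates to $A$, and $\lim\tau^{-1}[-,-]$ is a quadratic Poisson bracket $q_{n,k}(\eta)$. The excluded case $k=n-1$ gives the polynomial algebra for all $\tau$. Our main result is the following.

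\begin{theorem}\label{thm:main}
Let $\star$ be Kontsevich's star product for $\hbar\,q_{n,k}(\eta)$. Then
$$
\sum_{r\in\Z/n}\frac{\theta_{j-i+(k-1)r}(0)}{\theta_{j-i-r}(-\hbar)\,\theta_{kr}(\hbar)}\;x_{j-r}\star x_{i+r}=0
$$
for all $i,j$. Multiplied by $\hbar$, these are defining relations, so $A_\hbar=Q_{n,k}(\eta,\hbar)$.
\end{theorem}

Thus neither the curve nor the translation receives any quantum correction, and no change of generators is needed. On these families Kontsevich's questions have positive answers. The space of relations is a holomorphic, doubly periodic function of $\hbar\in\C$, and $\hbar$ is recovered from it by an elliptic integral.

In three variables the theorem covers all unimodular quadratic brackets by continuity. These are the brackets $\{x_{i+1},x_{i+2}\}=\partial f/\partial x_i$ with $f$ a cubic form. Put $\He(f)=-\frac1{24}\det(\partial_i\partial_jf)$. Normalize the classical invariants $g_2,g_3$ of $f$, of degrees $4$ and $6$, by the identity
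\begin{equation}\label{eq:hesse}
\He\big(\lambda f+\mu\He(f)\big)\equiv
\big(\lambda^3-\tfrac14g_2\lambda\mu^2-\tfrac14g_3\mu^3\big)\He(f)\pmod f
\end{equation}
(see \cite{Fi}, where $c_4=12g_2$ and $c_6=216g_3$). Let $\Sym$ replace each monomial $x_ax_b$ by $\frac12(x_a\star x_b+x_b\star x_a)$.

\begin{corollary}\label{cor:cubic}
Let $f$ be any ternary cubic form, and let $\wp$ be the Weierstrass function with invariants $g_2,g_3$. Then Kontsevich's quantization of the bracket of $f$ is defined by the relations
$$
\wp'(\hbar)\,[x_{i+1},x_{i+2}]_\star+2\Sym\frac{\partial}{\partial x_i}\big(\wp(\hbar)f+\He(f)\big)=0,\qquad i\in\Z/3,
$$
multiplied by the cube of the Weierstrass function $\sigma(\hbar)$. Their coefficients are entire functions of $(\hbar,f)$.
\end{corollary}

For $f=x_0x_1x_2$ one has $\He(f)=-f/12$ and $\wp(\hbar)=\frac1{12}+\frac14\sinh^{-2}(\hbar/2)$. The relations become $x_i\star x_{i+1}=e^\hbar\,x_{i+1}\star x_i$.

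Theorem \ref{thm:main} makes the formality theorems available for the elliptic algebras. Put
$$
c=\gcd(n,k+1),\qquad m=n/c\ \ge 2 .
$$
The next statement was asserted by Feigin and Odesskii for generic parameters (see \cite[\S3]{Od}, and \cite{FO} for $k=1$). We know of no published proof for general $k$.

\begin{theorem}\label{thm:center}
For every $\eta$ and all but countably many $\tau$, the center of $Q_{n,k}(\eta,\tau)$ is a polynomial algebra on $c$ generators of degree $m$.
\end{theorem}

The Hochschild homology of generic elliptic algebras was computed for $n=3$ by Van den Bergh \cite{VdB} and for $n=4$ by Tagne Pelap \cite{TP}. For $c=1$ we obtain a topological answer in every dimension. In this case $q_{n,k}(\eta)$ has a Casimir $\Theta$ of degree $n$, unique up to scale. Let $\mathsf M=\{\Theta=1\}\subset V$ be its Milnor fiber. Let $H^j(\mathsf M)_d$ be the subspace of $H^j(\mathsf M,\C)$ on which pullback along $v\mapsto e^{2\pi i/n}v$ acts by $e^{2\pi id/n}$.

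\begin{theorem}\label{thm:HH}
Suppose $c=1$. For every $\eta$ and all but countably many $\tau$, the algebra $Q=Q_{n,k}(\eta,\tau)$ satisfies
$$
\HH^j(Q)_d\;\cong\;H^j(\mathsf M)_d\oplus H^{j-1}(\mathsf M)_d\,\epsilon\qquad(d>-n),
$$
where $\epsilon$ stands for the Euler derivation. The only nonzero group of weight $d\le-n$ is $\HH^n(Q)_{-n}=\C$.

The same formulas hold over $\C(\!(\hbar)\!)$ for $\tau=\hbar$. There the Batalin--Vilkovisky operator kills the first summand and sends $a\epsilon$ to $\pm(n+d)a$.
\end{theorem}

The proof of Theorem \ref{thm:main} has two steps. A bound on Poisson cohomology shows that $A_\hbar=Q_{n,k}(\eta(\hbar),\tau(\hbar))$ for two unknown power series. The main step determines these series. We construct two traces on a localization of $A_\hbar$ and evaluate each on one commutator in two ways. The resulting period identity, Theorem \ref{thm:period}, applies to arbitrary unimodular quadratic brackets.

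The idea of matching parameters by periods is due to Kontsevich, who sketched it for Sklyanin algebras in terms of periodic cyclic homology \cite[\S\S1.31--1.32]{K08}. The compatibility of formality with the Gauss--Manin connection was proved in \cite{CFW}. Lindberg and Pym carried out the program for toric brackets, and Matviichuk, Pym and Schedler treated a class of their deformations; see \cite[\S7]{MPS} for both.

The description of the symplectic leaves by vector bundles goes back to \cite{FO}. It has been developed for a bracket defined on a space of extensions. For that bracket, Safronov \cite{Saf} constructed the symplectic groupoid, Gorodetsky and Markarian \cite{GM} found the isotropy algebras, and Hua and Polishchuk \cite{HP23} showed that there are no Poisson vector fields. Pym and Schedler \cite{PS} computed the deformations for $k=1$ and $n$ odd. The comparison of that bracket with the limit of \eqref{eq:rel} is made in \cite{HP18} for $k=1$ only, so we derive the geometry we need directly from \eqref{eq:rel}.

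The paper is laid out as follows. In \S\ref{sect:pre} we state the results we quote. In \S\ref{sect:hecke} we describe $q_{n,k}$ by Hecke modifications, and in \S\ref{sect:coh} we study its Poisson cohomology. In \S\ref{sect:period} we prove the period identity. The results stated above are proved in \S\ref{sect:quant}.

\begin{convention}
The ground field is $\C$, and $e(z)=e^{2\pi iz}$. Star products are normalized by $[f,g]_\star=\hbar\{f,g\}+O(\hbar^2)$. We write $\PP$ for the space of lines in $V$, and identify functions on $\PP$ with functions of degree zero on $V$. A subscript $d$ denotes the weight, with $x_i$ of weight $1$ and $\partial/\partial x_i$ of weight $-1$. The Poisson cohomology $\HP^\bullet$ of a variety is the hypercohomology of its algebraic Poisson complex. The traceless part of $\End$ is $\End_0$.
\end{convention}

\section{Preliminaries on elliptic algebras and quantization}\label{sect:pre}

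\subsection{Elliptic algebras}

We use the theta functions of \cite{CKS1}. They satisfy
\begin{equation}\label{eq:theta}
\theta_\alpha(z+\tfrac1n)=e(\tfrac\alpha n)\,\theta_\alpha(z),\qquad
\theta_\alpha(z+\tfrac\eta n)=e\big(-z-\tfrac1{2n}+\tfrac{n-1}{2n}\eta\big)\,\theta_{\alpha+1}(z).
\end{equation}
The zeros of $\theta_\alpha$ are simple and form the set $-\frac\alpha n\eta+\frac1n\Z+\Z\eta$.

\begin{theorem}[Chirvasitu--Kanda--Smith]\label{thm:CKS}
$(1)$ \textup{(\cite{CKS4})} If $\tau$ has infinite order in $\C/\Lambda$, then $Q_{n,k}(\eta,\tau)$ is Koszul and has the Hilbert series of $A$.

$(2)$ \textup{(\cite{CKS2}, following \cite{OF,Od})} There are an integer $g\ge1$ and a nonzero vector $\mathbf m\in\Z^g$, depending only on $n,k$, and theta functions $w_0,\dots,w_{n-1}$ on $\C^g$ with the following properties. They are independent of $\tau$ and holomorphic in $\eta$. They are sections of one line bundle on $(\C/\Lambda)^g$ and define a finite morphism to $\PP$. The relations \eqref{eq:rel} hold when each $x_ax_b$ is replaced by $w_a(z)w_b(z+\tau\mathbf m)$.
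\end{theorem}

The first entry of $\mathbf m$ is $\pm(n-k-1)$. For $k=1$ one has $g=1$, and the morphism embeds $\C/\Lambda$ as a curve of degree $n$.

Define an operator on $A_1\otimes A_1$, a form of Belavin's $R$-matrix, by
$$
R(u,v)(x_i\otimes x_j)=\theta_0'(0)\sum_r\frac{\theta_{j-i+(k-1)r}(u+v)}{\theta_{j-i-r}(u)\,\theta_{kr}(v)}\;x_{i+r}\otimes x_{j-r}.
$$
Let $\Pi$ be the flip. The pole along $u=0$ comes from $r=j-i$, and the pole along $v=0$ from $r=0$. Therefore
\begin{equation}\label{eq:Rexp}
R(u,v)=\frac{\Pi}{u}+\frac1v+R_0+(\text{a holomorphic term vanishing at the origin}).
\end{equation}
The relations \eqref{eq:rel} span the image of $\tau\Pi R(-\tau,\tau)=\Pi-1+\tau\Pi R_0+O(\tau^2)$. We use this operator to define the family at $\tau=0$, where its fiber is $A$.

By Theorem \ref{thm:CKS}(1), each graded piece of the family has its generic dimension at $(\eta_0,0)$. Hence the family is flat over $\C[\![\eta-\eta_0,\tau]\!]$ for every $\eta_0$. Its Poisson bracket $\pi_\eta:=q_{n,k}(\eta)$ is given by
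\begin{equation}\label{eq:bracket}
\{x_i,x_j\}=\text{the image of }R_0(x_i\otimes x_j)\text{ in }A_2 .
\end{equation}

Let $\Gamma$ be the finite Heisenberg group generated by $\gamma_1:x_i\mapsto e(i/n)x_i$ and $\gamma_2:x_i\mapsto x_{i+1}$. It acts irreducibly on $V$, and its diagonal action commutes with $R(u,v)$. So it preserves the relations and $\pi_\eta$. The divergence of $\pi_\eta$ is a $\Gamma$-invariant linear vector field of trace zero, and so vanishes. Thus $\pi_\eta$ is unimodular.

\subsection{Quantization}

We need three facts about Kontsevich's star product for a quadratic bracket $\pi$. Let $\partial$ be the Poisson boundary on $1$-forms, so that $\partial(a\,db)=\{a,b\}$.

\begin{theorem}\label{thm:formality}
$(1)$ \textup{(Kontsevich \cite[\S2.3]{K01})} Let $\cO$ be a complete noetherian local $\C$-algebra with residue field $\C$. The star product gives a bijection from quadratic Poisson brackets with coefficients in the maximal ideal of $\cO$ to flat graded deformations of $A$ over $\cO$ with the given generators. The bijection is $\mathrm{GL}(V)$-equivariant and natural in $\cO$.

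$(2)$ \textup{(Kontsevich \cite[\S8]{K03})} There is a weight-preserving quasi-isomorphism from the Poisson complex of $\hbar\pi$ to the Hochschild complex of $A_\hbar$. Modulo $\hbar$ it is the Hochschild--Kostant--Rosenberg map.

$(3)$ \textup{(Shoikhet \cite{Sh}, Willwacher \cite{Wi})} There are series $\fS_0(a)=a+O(\hbar)$ and $\fS_1(a,b)=a\,db+O(\hbar)$ of differential and bidifferential operators with polynomial coefficients such that
\begin{equation}\label{eq:chains}
\fS_0([a,b]_\star)=\hbar\,\partial\fS_1(a,b),\qquad \fS_1(a,1)=0,\qquad \fS_1(1,b)=d\fS_0(b).
\end{equation}
\end{theorem}

In (3), $\fS_0$ and $\fS_1$ are the first two components of Shoikhet's morphism on normalized Hochschild chains, twisted by $\hbar\pi$. The last identity comes from Willwacher's theorem that this morphism intertwines the Connes operator with $d$.

A quadratic bracket descends to $\PP$. Its \emph{isotropy algebra} at $\ell\in\PP$ is the kernel $\fg_\ell$ of $\pi:T_\ell^*\PP\to T_\ell\PP$, with $[df,dg]=d\{f,g\}$.

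\begin{lemma}\label{lem:char}
Let $\pi$ be unimodular and quadratic. Let $f$ be a function near $\ell\in\PP$ with $h=df(\ell)\in\fg_\ell$, and let $s$ be a homogeneous function of degree $d$ near $\ell$. Then on the line $\ell$ we have
$$
\{s,f\}=\tfrac dn\tr(\ad h)\,s .
$$
\end{lemma}

\begin{proof}
The vector field $\{f,-\}$ on $\PP$ vanishes at $\ell$. So it is enough to treat a linear form $s=x$ that is nonzero on $\ell$. The constant volume form of $V$ is $x^{n-1}dx\wedge\mathrm{vol}$, with $\mathrm{vol}$ a volume form on the chart $x\ne0$ of $\PP$. Unimodularity gives $n\{f,\log x\}+\mathrm{div}_{\mathrm{vol}}\{f,-\}=0$. The divergence at $\ell$ is the trace of $\{f,-\}$ on $T^*_\ell\PP$. It equals $\tr(\ad h)$, because the action on $T_\ell^*\PP/\fg_\ell$ preserves a symplectic form.
\end{proof}

\section{Elliptic brackets and Hecke modifications}\label{sect:hecke}

In this section and the next, $\pi=\pi_\eta$. Let $E=\C/\frac1n\Lambda$, with coordinate $u$ and origin $o$.

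\subsection{Vector bundles on $E$}

We recall some standard facts \cite{At,Tu,PolBook}. The \emph{class} of a bundle is its pair (rank, degree), its slope is denoted by $\mu$, and $\langle(r,d),(r',d')\rangle=rd'-r'd$.

A bundle is stable if and only if it is simple. A stable bundle has primitive class, and it is determined by its class and its determinant. If $G,G'$ are semistable and $\mu(G)<\mu(G')$, then
$$
\Hom(G',G)=0=\Ext^1(G,G'),\qquad \dim\Hom(G,G')=\langle G,G'\rangle .
$$
Every Harder--Narasimhan (HN) filtration splits. The bundles of HN type $(\mathbf v_1,\dots,\mathbf v_s)$, listed by decreasing slope, form a smooth locally closed substack of codimension $\sum_{i<j}\langle\mathbf v_j,\mathbf v_i\rangle$. This remains true if the determinant is fixed.

Write $(n,k+1)=c\,\mathbf z$, so that $\mathbf z$ is primitive of rank $m$. A Fourier--Mukai transform identifies semistable bundles of class $c\,\mathbf z$ with torsion sheaves of length $c$. With the determinant fixed, their stack is therefore \'etale locally that of traceless $c\times c$ matrices up to conjugation, and their coarse moduli space is $\PP^{c-1}$. For such a bundle $F$ put
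$$
\nu(F)=\max\{\dim\Hom(G,F): G\text{ stable of class }\mathbf z\}.
$$
This is the largest dimension of an eigenspace of the corresponding matrix. The locus $\nu\ge j$ has codimension at least $j^2-1$. The locus $\nu=1$ is smooth over $\PP^{c-1}$ and has one isomorphism class over each point.

\subsection{The cotangent Lie algebroid}

Let $\fg=\mathfrak{sl}(V)$. Take the constant term of $R(u,v)$ at $v=0$, transpose both tensor factors, and project to $\fg\otimes\fg$. Call the result $r(u)$. By \eqref{eq:Rexp},
$$
r(u)=\Omega/u+r_0+O(u),
$$
where $\Omega$ is dual to the trace form. The poles of $r$ are simple and lie in $\frac1n\Lambda$.

By \eqref{eq:theta}, the shift $u\mapsto u+\frac1n$ multiplies the $r$-th term of $R$ by $e(kr/n)$. The shift $u\mapsto u+\frac\eta n$ multiplies each coefficient by $e(-v)$ and replaces $i$ by $i-1$ in it. Hence
$$
r(u+\tfrac1n)=(\Ad\gamma_1^k\otimes1)\,r(u),\qquad r(u+\tfrac\eta n)=(\Ad\gamma_2\otimes1)\,r(u),
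$$
where $\Gamma$ acts on $V=A_1^*$ contragrediently.

On $V$ we have $\gamma_1^k\gamma_2=e(-k/n)\gamma_2\gamma_1^k$. So the equations
$$
s(u+\tfrac1n)=\gamma_1^k\,s(u),\qquad s(u+\tfrac\eta n)=e(-ku)\,\gamma_2\,s(u)
$$
define a bundle $\cV$ on $E$ of class $\mathbf v=(n,k)$, with fiber $V$ at $o$. Its traceless endomorphisms form a sum of $n^2-1$ nontrivial line bundles of degree zero, so $\cV$ is stable.

For $N\in\fg$, the function $(1\otimes\tr(N\,\cdot))\,r(u)$ is thus the unique traceless meromorphic endomorphism of $\cV$ whose only pole is a simple pole at $o$ with residue $N$. This is the familiar description of the elliptic $r$-matrix (see \cite{Pol}). Since $r$ is $\Gamma$-invariant, $-r_{21}(-u)$ has the same properties as $r(u)$. The two are therefore equal, and $r_0$ is skew.

For $\ell\in\PP$, let $F_\ell\supset\cV$ be the sheaf of sections with at most a simple pole at $o$ and residue in $\ell$. Its class is $(n,k+1)$. Let $\fM$ be the stack of bundles of this class with determinant isomorphic to $(\det\cV)(o)$, with isomorphisms taken up to scalars. We obtain a morphism
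$$
p:\PP\to\fM,\qquad \ell\mapsto F_\ell .
$$
For $F$ in $\fM$, let $\PP_F\cong\PP^{n-1}$ be the space of quotients $\lambda:F\to\cO_o$, and put $K_\lambda=\ker\lambda$. The fiber of $p$ over $F$ is the open set
$$
U_F=\{\lambda\in\PP_F: K_\lambda\text{ is stable}\}.
$$

\begin{lemma}\label{lem:KS}
Let $K\subset F$ be bundles of rank $n$ with $F/K\cong\cO_o$. Consider the Kodaira--Spencer map to $\Ext^1(F,F)_0$ obtained by varying $F$ with $K$ fixed, and the one to $\Ext^1(K,K)_0$ obtained by varying $K$ with $F$ fixed. Both have cokernel dual to $\End_0K\cap\End_0F$. In particular, $p$ is smooth.
\end{lemma}

\begin{proof}
Let $\fg_{\rm out}\subset\fg(\!(u)\!)$ be the traceless endomorphisms of $F$ over $E\setminus o$. Let $\fg_K$ and $\fg_F$ be those of the completed stalks at $o$. Then $\Ext^1(F,F)_0=\fg(\!(u)\!)/(\fg_{\rm out}+\fg_F)$, and the modifications of $K$ form one orbit of $\fg_K$. So the first cokernel is $\fg(\!(u)\!)/(\fg_{\rm out}+\fg_F+\fg_K)$, and by symmetry so is the second. Each of the three summands is its own annihilator for the pairing $\res\tr$, which gives the claim. For $K=\cV$ the intersection is zero.
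\end{proof}

\begin{proposition}\label{prop:algebroid}
The cotangent Lie algebroid of $(\PP,\pi)$ is isomorphic to the relative tangent algebroid $T_{\PP/\fM}$. The transpose of the Kodaira--Spencer map, normalized by a constant independent of $\ell$, is an isomorphism of Lie algebras $\End_0F_\ell\cong\fg_\ell$. The symplectic leaves are the sets $\{\ell:F_\ell\cong F\}$.
\end{proposition}

\begin{proof}
An arrow of the groupoid $\PP\times_\fM\PP$ is an automorphism of $\cV$ over $E\setminus o$, up to scalars, that carries $F_\ell$ to some $F_{\ell'}$. Arrows are composed by multiplication. So the fiber of $T_{\PP/\fM}$ at $\ell$ consists of the $X\in\fg_{\rm out}$ such that $X-\xi\in\fg_{F_\ell}$ for some $\xi\in\fg$. The anchor sends $X$ to $\xi_\PP(\ell)$, where $\xi_\PP$ is the vector field on $\PP$ induced by $v\mapsto\xi v$. The bracket of two sections is
$$
-[X,X']+\mathrm{anchor}(X)X'-\mathrm{anchor}(X')X .
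$$

Identify $T_\ell^*\PP$ with $\mathfrak n_\ell=\Hom(V/\ell,\ell)\subset\fg$ by the trace form. We have
$$
\fg_{F_\ell}=u^{-1}\mathfrak n_\ell\oplus\{\xi:\xi\ell\subset\ell\}\oplus u\,\fg[\![u]\!].
$$
So $X$ is any element with at most a simple pole and with residue in $\mathfrak n_\ell$, and one can take $\xi$ to be its constant term. Hence $X\mapsto-\res X$ is an isomorphism of vector bundles $T_{\PP/\fM}\to T^*\PP$. We check that it respects anchors and brackets.

Write $r_0=\sum a\otimes b$. By \eqref{eq:bracket}, $\{f,g\}=\sum(a_\PP f)(b_\PP g)$ for functions on $\PP$. Let $N_f$ be the $\fg$-valued function corresponding to $df$, so that $\tr(N_f\xi)=\xi_\PP f$. As $r_0$ is skew, $df$ corresponds to the section
$$
X_f=-N_f/u+\sum(a_\PP f)\,b+O(u),
$$
whose anchor is $\{f,-\}$. It remains to show that
\begin{equation}\label{eq:algebroid}
X_{\{f,g\}}=-[X_f,X_g]+\{f,X_g\}-\{g,X_f\}.
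\end{equation}
Since $\mathfrak n_\ell$ is abelian, both sides have at most a simple pole, and it suffices to compare residues. After pairing with $\xi\in\fg$, the equality of residues reads
$$
\xi_\PP\{f,g\}=-\sum([\xi,a]_\PP f)(b_\PP g)-\sum(a_\PP f)([\xi,b]_\PP g)+\{f,\xi_\PP g\}+\{\xi_\PP f,g\}.
$$
This holds because $[\xi_\PP,a_\PP]=-[\xi,a]_\PP$. So \eqref{eq:algebroid} is proved.

The kernel of the anchor is $\fg_{\rm out}\cap\fg_{F_\ell}=\End_0F_\ell$, with the opposite bracket. So $X\mapsto\res X$ is a Lie isomorphism $\End_0F_\ell\to\fg_\ell$. The Kodaira--Spencer class of $\xi_\PP(\ell)$ is represented by $\xi\in\fg(\!(u)\!)$, and its Serre pairing with $X$ is $\res\tr(X\xi)$. This gives the second assertion. The last one follows because each $U_F$ is open in a projective space, and so is connected or empty.
\end{proof}

\begin{definition}\label{def:expanding}
Let $S$ be a smooth locally closed subvariety of $\PP$, for any unimodular quadratic bracket. A closed holomorphic $1$-form $\beta$ on $S$ is \emph{expanding, with constant $\kappa$}, if the following holds for every $\ell\in S$ and every $h\in T_\ell^*\PP$ extending $\beta(\ell)$. The covector $h$ lies in $\fg_\ell$, the eigenvalues of $\ad h$ on the conormal space of $S$ are positive, and $\tr(\ad h)=n\kappa$.
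\end{definition}

Call $\ell$ semistable or unstable according as $F_\ell$ is. Let $\PP^{ss}$ be the semistable locus, and $V^{ss}\subset V\setminus0$ the cone over it.

\begin{lemma}\label{lem:HN}
Let $S\subset\PP$ be the locus where $F_\ell$ has a given unstable HN type.

$(1)$ For $\ell\in S$ there is $h\in\fg_\ell$ such that $\ad h$ has nonnegative eigenvalues and positive trace.

$(2)$ $S$ is smooth and carries an expanding form with $\kappa>0$.
\end{lemma}

\begin{proof}
Write $F_\ell=\bigoplus F_i$, with $F_i$ semistable of decreasing slopes. Fix real numbers $t_1>t_2>\cdots$ with $\sum t_i\rk F_i=0$, and let $h$ act on $F_i$ by $t_i$. Then $\ad h$ is zero on each $\End F_i$, and equals $t_i-t_j>0$ on $\Hom(F_j,F_i)$ for $i<j$. There are no other endomorphisms. The trace is $\sum_{i<j}(t_i-t_j)\langle F_j,F_i\rangle$, which is positive and constant on $S$. This proves (1).

Since $p$ is smooth, $S$ is smooth. Its conormal space is the nilpotent ideal $\bigoplus_{i<j}\Hom(F_j,F_i)$ of $\fg_\ell$. The determinants of the HN factors give morphisms $\delta_i:S\to E$. Put $\beta=\sum t_i\,\delta_i^*du$. The differential of $\delta_i$ is the trace of the Kodaira--Spencer class of $F_i$. So after rescaling $\beta$ by a constant, $\beta(\ell)$ is the restriction of $h$. Any other extension differs from $h$ by an element of the nilpotent ideal, and has the same eigenvalues.
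\end{proof}

\section{Poisson cohomology of the elliptic brackets}\label{sect:coh}

\subsection{Localization to the semistable locus}

The bracket on $V$ makes each $\cO(d)$ a Poisson module on $\PP$.

\begin{proposition}\label{prop:local}
For $d>-n$ the restriction maps
$$
\HP^\bullet(\PP;\cO(d))\to\HP^\bullet(\PP^{ss};\cO(d)),\qquad \HP^\bullet(A)_d\to\HP^\bullet(V^{ss})_d
$$
are isomorphisms. Moreover, the following sequence is exact:
\begin{equation}\label{eq:cone}
\HP^{j-1}(\PP;\cO(d))\longrightarrow\HP^j(A)_d\longrightarrow\HP^j(\PP;\cO(d)).
\end{equation}
\end{proposition}

\begin{proof}
The unstable locus is a closed union of leaves. The singular locus and the rank loci of such a set are again unions of leaves. So the unstable locus has a finite stratification by smooth Poisson subvarieties $S$ of constant rank. For the first map it suffices to show that the local cohomology of the Poisson complex along each $S$ is acyclic.

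Let $N$ be the normal bundle of $S$. Filter the local cohomology by the annihilators of the powers of the ideal of $S$. The graded pieces are the cochain complexes of the Lie algebroid $T^*\PP|_S$ with coefficients in
$$
W_j=S^jN\otimes\det N\otimes\cO(d),\qquad j\ge0 .
$$
Filter these in turn by the Hochschild--Serre filtration for the bundle of isotropy algebras. We get bounded complexes of vector bundles with $\cO_S$-linear differentials. Their fibers are sums of shifts of the Lie algebra cochain complexes $C^\bullet(\fg_\ell,W_{j,\ell})$. It is enough to show that these fibers are acyclic.

Take $h$ as in Lemma \ref{lem:HN}(1). Since the rank is constant on $S$, the quotient $\fg_\ell/N_\ell^*$ is abelian. So $N_\ell^*$ contains all the nonzero eigenspaces of $\ad h$, and $h$ acts on $\det N_\ell$ by $-\tr(\ad h)$. It acts on $\cO(d)_\ell$ by $-\frac dn\tr(\ad h)$, by Lemma \ref{lem:char}. Its eigenvalues on $N_\ell$ and on $\fg_\ell^*$ are nonpositive. So all its eigenvalues on the cochain complex are at most
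$$
-\big(1+\tfrac dn\big)\tr(\ad h)<0 .
$$
The action of $h$ is null-homotopic by the Cartan formula, so the complex is acyclic.

The local cohomology of polyvector fields at $0\in V$ has weights at most $-n$. Hence $\HP^\bullet(A)_d=\HP^\bullet(V\setminus0)_d$. As a complex of sheaves on $\PP$, the polyvector fields of weight $d$ on $V\setminus 0$ form an extension of $\Lambda^\bullet T_\PP(d)$ by $\epsilon\wedge\Lambda^{\bullet-1}T_\PP(d)$, where $\epsilon$ is the Euler field. This gives \eqref{eq:cone}, and the five lemma gives the second isomorphism.
\end{proof}

\subsection{The topology of the fibers}

Let $F$ in $\fM$ be semistable, and put $D_F=\PP_F\setminus U_F$. Choose a stable bundle $\cV'\not\cong\cV$ of class $\mathbf v$. Then $K_\lambda$ is unstable exactly when $\Hom(\cV',K_\lambda)\ne0$. This space is the kernel of the map $\Hom(\cV',F)\to\Hom(\cV',\cO_o)$, an $n\times n$ matrix linear in $\lambda$. So $D_F$ is the zero set of a form of degree $n$.

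There is a unique decomposition $\mathbf v=\mathbf a+\mathbf b$ into classes of positive rank with $\langle\mathbf b,\mathbf a\rangle=1$. It is the only HN type of codimension one. We have $\langle\mathbf a,F\rangle=\rk\mathbf a-1$, and $\rk\mathbf a=1$ would force $n\mid k+1$. Hence $\mu(\mathbf a)<\mu(F)$.

An HN type of codimension two has two terms, with $\langle\mathbf v_2,\mathbf v_1\rangle=2$. They cannot both be primitive, for then they would agree modulo $2$ and $\mathbf v$ would be divisible by $2$. So the type is
\begin{equation}\label{eq:types}
(2\mathbf a,\ \mathbf b-\mathbf a)\qquad\text{or}\qquad(\mathbf a-\mathbf b,\ 2\mathbf b).
\end{equation}

Let $D_F^\circ\subset D_F$ be the open subset where $K_\lambda$ has type $(\mathbf a,\mathbf b)$. Let $\delta:D_F^\circ\to E$ be the determinant of the destabilizing subbundle.

\begin{lemma}\label{lem:fibers}
$(1)$ If $\nu(F)\le2$, then $U_F$ is nonempty and connected.

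$(2)$ If $\nu(F)=1$, then $H^1(U_F)=0$. The variety $D_F^\circ$ is smooth and irreducible, and $\delta^*:H^1(E)\to H^1(D_F^\circ)$ is injective.

$(3)$ If $F$ is a sum of $c$ pairwise non-isomorphic stable bundles, then the residue map is an isomorphism from $H^2(U_F)$ onto $\delta^*H^1(E)\subset H^1(D^\circ_F)$.
\end{lemma}

\begin{proof}
(1) Let $B\subset\PP_F$ be the set of $\lambda$ that vanish on some stable subbundle of class $\mathbf z$. Its codimension is at least $m+1-\nu(F)$.

Suppose that a nonscalar endomorphism $a$ of $F$ preserves $K_\lambda$. After subtracting a scalar we have $\lambda a=0$. The image of $a$ is semistable of slope $\mu(F)$, so $\lambda\in B$. By Lemma \ref{lem:KS}, the map $\lambda\mapsto K_\lambda$ to the stack of bundles with fixed determinant is therefore smooth outside $B$. If $\nu(F)\le2$, then $B\ne\PP_F$. Stable bundles are dense, so (1) follows.

\smallskip
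We record two observations for the rest of the proof.

(a) \emph{If $G\subset K_\lambda$ is a proper subbundle with $\mu(K_\lambda/G)\le k/n$, then $G\to F$ is injective on the fiber at $o$.} Otherwise the saturation $G'$ of $G$ in $F$ would satisfy $F/G'\cong K_\lambda/G$. This contradicts the semistability of $F$.

(b) \emph{Let $G$ run through an irreducible family of bundles whose HN slopes are less than $\mu(F)$. Then the triples $(G,\iota,\lambda)$, with $\iota:G\to F$ injective at $o$ and $\lambda\iota=0$, form an irreducible or empty variety.} Indeed $\Ext^1(G,F)=0$, so this variety is a projective bundle over an open subset of a vector bundle.

\smallskip
(2) The set $D_F^\circ$ is disjoint from $B$, so it is smooth. Now $B$ has codimension at least $2$, so $D_F^\circ$ is dense in the hypersurface $D_F$. By (a), $D_F^\circ$ is open in the variety of triples $(G,[\iota],\lambda)$ with $G$ stable of class $\mathbf a$. As in (b), it is irreducible and birational over $E$ to $E\times\PP^{n-3}$. So $\delta^*$ is injective. The complement of an irreducible hypersurface in projective space has $H^1=0$.

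\smallskip
(3) Let $\widetilde D$ be the normalization of $D_F$, and let $\widetilde Z$ be the preimage of $Z=D_F\setminus D_F^\circ$. We claim that over each component of $Z$ of dimension $n-3$ there is exactly one such component of $\widetilde Z$.

At a general point of such a component, $K_\lambda$ has one of the types \eqref{eq:types} and is a sum of three pairwise non-isomorphic stable bundles. Outside $B$ this follows from smoothness. A component of $B$ has dimension $n-3$ only if $m=2$. It then consists of the $\lambda$ vanishing on one summand $G$ of $F=G\oplus F'$, and $K_\lambda=G\oplus\ker(\lambda|_{F'})$. Since $\langle\mathbf v-\mathbf z,\mathbf z\rangle=m=2$, the second summand has class $2\mathbf b$. The argument for (1), applied to $F'$, shows that for general $\lambda$ this summand is a general bundle of its class and determinant. So it is a sum of two non-isomorphic stable bundles.

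Let $D'\subset D_F$ be the open set consisting of $D_F^\circ$ and all points with three summands as just described. At the latter write $K_\lambda=K_1\oplus K_2\oplus K_3$, with nonincreasing slopes. Consider the projective scheme $I$ of pairs $(G,\lambda)$, where $G\subset F$ is a subsheaf of class $\mathbf a$ and $\lambda|_G=0$. Over a point of $D_F^\circ$ it has one point. Over a point of the first type in \eqref{eq:types} it has the two points $K_1$ and $K_2$. Over a point of the second type it has the two points $K_1\oplus K_2$ and $K_1\oplus K_3$.

The bundle $F$ has no nonzero nilpotent endomorphism, so $\Ext^1(G,F/G)=\Hom(F/G,G)^*=0$. The Quot scheme of all $G$ is therefore smooth of dimension $\rk\mathbf a-1$. By (a), the part of $I$ over $D'$ is open in a projective bundle over an open subset of this Quot scheme. So it is smooth of pure dimension $n-2$. It is finite and birational over $D'$, hence it is the normalization of $D'$.

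In both types, the two points over $\lambda$ correspond to the two orderings of the summands by nonincreasing slope. Apply (a) and (b) to the bundles $K_1\oplus K_2$. The triples for which $\lambda$ lies in $D'$ and has the given type form an open subset, and this subset maps onto the preimage in $I$ of the locus of that type. So the preimage is irreducible, provided that $\mu(K_1)<\mu(F)$.

The only other possibility is $\mu(K_1)=\mu(F)$, in the second type. Then $K_1$ is one of the $c$ summands of $F$, and the locus splits into $c$ disjoint parts. Each part has irreducible preimage, by (b) applied to $K_2\to F/K_1$. This proves the claim.

Let $e=n-2$ be the dimension of $D_F$. The hyperplane class vanishes on $U_F$ and $H^3(\PP_F)=0$, so $H^2(U_F)\cong H_{2e-1}(D_F)$. The residue map is the first arrow in the exact sequence
$$
0\to H_{2e-1}(D_F)\to H^1(D_F^\circ)\to H_{2e-2}(Z).
$$
There is a similar sequence for $\widetilde D$ and $\widetilde Z$. By the claim, $H_{2e-2}(\widetilde Z)\to H_{2e-2}(Z)$ is bijective. Therefore
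$$
H_{2e-1}(D_F)=H_{2e-1}(\widetilde D)=H^1(\widetilde D_{\rm reg}).
$$
By the Lefschetz theorem, the last group embeds in $H^1$ of a general complete intersection curve, which is smooth and projective. So it is pure of weight one, and equals $H^1$ of a smooth projective model of $D_F$. By the proof of (2), this is $\delta^*H^1(E)$.
\end{proof}

\subsection{Cohomology in low degrees}

The next bound is needed only to place $A_\hbar$ in the elliptic family and to find the Casimirs. As mentioned in \S\ref{sect:intro}, parts of it have counterparts in \cite{HP23,PS}.

\begin{lemma}\label{lem:low}
$\HP^1(\PP)=0$ and $\dim\HP^2(\PP)\le2$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:local} we may replace $\PP$ by $\PP^{ss}$. Present the semistable part of $\fM$ as $[Y/\mathsf G]$, where $Y$ is a smooth irreducible locally closed subscheme of a Quot scheme, $\mathsf G$ is a projective linear group, and $Y\to\PP^{c-1}$ is a good quotient. Let $q:U\to Y$ be the pullback of $p$. Its fibers are the $U_F$, and $U$ is a principal $\mathsf G$-bundle over $\PP^{ss}$. Put $\mathcal K=Rq_*\Omega^\bullet_{U/Y}$. Since $\mathsf G$ is reductive, Proposition \ref{prop:algebroid} gives
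$$
\HP^\bullet(\PP^{ss})=H^\bullet(Y,\mathcal K)^{\mathsf G}.
$$

Let $\mathcal K'$ be the cone of $\cO_Y\to\mathcal K$. At a scheme point $y$ of codimension $e$, its derived fiber is the reduced de Rham cohomology of the fiber of $q$. We have $\nu=1$ at $y$ if $e\le2$, and $\nu\le2$ if $e\le 7$. By Lemma \ref{lem:fibers}, the derived fiber lies in degrees $\ge2$ for $e\le1$, and in degrees $\ge1$ for $e\le3$. It always lies in degrees $\ge-1$. In particular it lies in degrees $\ge3-e$ whenever $e\ge1$.

Let $\mathcal H^j(\mathcal K')$ be the lowest nonzero cohomology sheaf, and let $y$ be an associated point of it. The Koszul complex of the regular local ring $\cO_y$ gives
$$
0\ne\Hom\big(k(y),\mathcal H^j(\mathcal K')_y\big)=\Ext^j\big(k(y),\mathcal K'_y\big)\cong H^{j-e}\big(\mathcal K'\otimes^Lk(y)\big).
$$
So $j\ge2$, and $j=2$ forces $e=0$. Hence $\mathcal H^0(\mathcal K)=\cO_Y$, $\mathcal H^1(\mathcal K)=0$, and $\mathcal H^2(\mathcal K)$ is torsion free.

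By Lemma \ref{lem:fibers}(3), the residue at the generic point embeds $\mathcal H^2(\mathcal K)$ equivariantly in $\C(Y)\otimes H^1(E)$. We show that the image has no pole at a point $y$ of codimension one. The varieties $D_F^\circ$ form a smooth relative divisor $D^\circ$. So residues of sections near $y$ lie in $L=H^1_{dR}(D^\circ/\cO_y)$. Let $t$ be a uniformizer. The special fiber of $D^\circ$ is geometrically connected, by Lemma \ref{lem:fibers}(2). The long exact sequence for multiplication by $t$ then shows that $L$ is torsion free, and that $L/tL$ embeds in $H^1_{dR}$ of the special fiber. By Lemma \ref{lem:fibers}(2) again, $\delta^*:\cO_y\otimes H^1(E)\to L$ is injective modulo $t$. So its image is saturated, as required.

Thus $\mathcal H^2(\mathcal K)\subset\cO_Y\otimes H^1(E)$. Finally, $H^i(Y,\cO_Y)^{\mathsf G}=H^i(\PP^{c-1},\cO)$ is $\C$ for $i=0$ and zero otherwise. The lemma follows from the hypercohomology spectral sequence.
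\end{proof}

\begin{corollary}\label{cor:family}
Let $\mathcal P$ be the scheme of $\Gamma$-invariant quadratic Poisson brackets on $V$. For $\eta_0$ outside a discrete set, the map $(\eta,t)\mapsto t\pi_\eta$ identifies the formal neighborhood of $(\eta_0,1)$ with that of $\pi_{\eta_0}$ in $\mathcal P$.
\end{corollary}

\begin{proof}
Suppose that $[\pi,X]$ is $\Gamma$-invariant, with $X$ a linear vector field. Averaging over $\Gamma$ replaces $X$ by a multiple of the Euler field, so $[\pi,X]=0$. Hence the tangent space of $\mathcal P$ at $\pi$ embeds in $\HP^2(A)_0$. This has dimension at most $2$, by \eqref{eq:cone} and Lemma \ref{lem:low}. So the map is a formal isomorphism wherever it is an immersion, and it remains to see that the line $\C\pi_\eta$ is not constant.

A general leaf in $\PP$ is the quotient of $U_F$ by a free action of the torus $\mathrm{Aut}(F)/\C^*$, with $F$ as in Lemma \ref{lem:fibers}(3). Since $H^1(U_F)=0$, the Leray spectral sequence shows that the leaf and $U_F$ have the same $\mathrm{Gr}^W_3H^2$. This is $H^1(E)(-1)$. So $\C\pi_\eta$ determines $E$ up to isogeny.
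\end{proof}

\begin{proposition}\label{prop:casimir}
The Poisson center of $A$ is a polynomial algebra on $c$ forms of degree $m$. Their common zero set in $\PP$ is the unstable locus.
\end{proposition}

\begin{proof}
The divisor in $\PP$ of a homogeneous Casimir is a union of leaves. Conversely, let $s$ be a nonconstant form whose divisor is a union of leaves. Then $\{\log s,-\}$ is a regular Poisson vector field on $\PP$, so it vanishes by Lemma \ref{lem:low}. Thus $s$ commutes with itself and with all functions of degree zero, and is a Casimir. The Poisson center is therefore generated by the equations of the prime divisors that are unions of leaves.

Let $G$ be stable of class $\mathbf z$. For $0\ne v\in\ell$, the space $\Hom(F_\ell,G)$ is the kernel of the map $\Hom(\cV,G)\to G_o$ given by evaluation at $v$. Both spaces have dimension $m$, so the determinant is a form $\Theta_G(v)$ of degree $m$. It is nonzero exactly when $F_\ell$ is semistable and $G$ is not one of its stable factors.

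Suppose $c\ge2$. Under the Fourier--Mukai transform, $\Theta_G$ becomes a value of the characteristic polynomial. So on $\PP^{ss}$ the divisors of the $\Theta_G$ are the pullbacks of a spanning family of hyperplanes in $\PP^{c-1}$. An unstable stratum with first term $\mathbf v_1$ has codimension at least $\langle c\,\mathbf z,\mathbf v_1\rangle\ge c$. So the open set where $F_\ell$ is semistable with $\nu=1$ has complement of codimension at least $2$. It follows that the $\Theta_G$ span a space of dimension $c$, and that a basis $\Theta_1,\dots,\Theta_c$ gives the map to $\PP^{c-1}$. On this open set the map is smooth and surjective, and its fibers are the leaves. The prime divisors in question are thus the pullbacks of the prime divisors of $\PP^{c-1}$. Their equations are polynomials in the $\Theta_i$, which are algebraically independent.

Suppose $c=1$. Then $\PP^{ss}\cong U_F$ is a single leaf, and it is the complement of $\{\Theta=0\}$, where $\Theta=\Theta_G$ for any $G\not\cong F$. This hypersurface is irreducible because $H^1(U_F)=0$. Let $s$ be its reduced equation, of degree $d\le n$. Then $s^{-1}$ is a nonzero element of $\HP^0(\PP^{ss};\cO(-d))$, whereas $\cO(-d)$ has no sections on $\PP$. Proposition \ref{prop:local} forces $d=n$, so $s$ is a multiple of $\Theta$.
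\end{proof}

\section{Traces and periods}\label{sect:period}

In this section $\pi$ is an arbitrary unimodular quadratic bracket. For $\tau\in\hbar\C\hb$, equip the holomorphic functions of $(\zeta,t)\in\C^2$, with coefficients in $\C\hb$, with the Moyal product
$$
f*g=\mathrm{mult}\circ\exp\Big(\frac\tau2(\partial_t\otimes\partial_\zeta-\partial_\zeta\otimes\partial_t)\Big)(f\otimes g).
$$
Thus
\begin{equation}\label{eq:moyal}
f(\zeta)e^{it}*g(\zeta)e^{jt}=f(\zeta-\tfrac{j\tau}2)\,g(\zeta+\tfrac{i\tau}2)\,e^{(i+j)t}\qquad(i,j\in\Z).
\end{equation}

\begin{theorem}\label{thm:period}
Let $W_0,\dots,W_{n-1}$ be power series in $\hbar$ whose coefficients are entire functions of $\zeta$. Suppose that
\begin{enumerate}
\item[$(1)$] $x_\alpha\mapsto W_\alpha(\zeta)e^t$ defines a homomorphism $\varphi$ from $A_\hbar$ to the Moyal algebra;
\item[$(2)$] there are $\omega,a,b\in\C\hb$ with $W_\alpha(\zeta+\omega)=e^{a\zeta+b}W_\alpha(\zeta)$ for all $\alpha$.
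\end{enumerate}
Let $X\subset\PP$ be an affine open set on which some linear form $x$ has no zero. Let $S\subset X$ be a smooth closed subvariety with an expanding form $\beta$ of constant $\kappa$. Let $\gamma$ be a path from $\zeta_0$ to $\zeta_0+\omega|_{\hbar=0}$ which $(W_0:\dots:W_{n-1})|_{\hbar=0}$ maps to a loop in $S$. Then
$$
\tau\oint_\gamma\beta=\hbar\,\kappa\,\omega .
$$
\end{theorem}

The period and $\kappa$ are complex numbers. So if $\kappa\neq0$, the ratio of $\hbar\omega$ to $\tau$ has no quantum corrections.

\begin{proof}
\emph{Step 1: extending $\varphi$.} Write $\varphi=\sum\hbar^j\varphi_j$. Then $\varphi_0=\psi^*$ for the map $\psi:\C^2\to V$ with components $W_\alpha e^t|_{\hbar=0}$. Take the coefficient of $\hbar^j$ in $\varphi(x_\alpha\star f)=\varphi(x_\alpha)*\varphi(f)$. It expresses $\varphi_j(x_\alpha f)-\psi^*(x_\alpha)\varphi_j(f)$ through differential operators and the $\varphi_i$ with $i<j$. By induction, each $\varphi_j$ is a differential operator along $\psi$, that is, a finite sum $\sum_Ic_I\,\psi^*\partial^I$.

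These formulas define $\varphi$ on germs of holomorphic functions on $V$. An identity between differential or bidifferential operators along $\psi$ holds on germs as soon as it holds on polynomials. So $\varphi$ is still a homomorphism, and it intertwines the Euler field with $\partial_t$.

The substitution $(\zeta,t)\mapsto(\zeta+\omega,\,t-a\zeta-b)$ is affine and symplectic, so it is an automorphism of $*$. It fixes each $\varphi(x_\alpha)$. It therefore fixes $\varphi(f)$ for all polynomials $f$, and hence for all germs. For a germ $f$ of degree zero this says that $\varphi(f)$ depends on $\zeta$ only, and that
\begin{equation}\label{eq:periodic}
\varphi(f)(\zeta+\omega)=\varphi(f)(\zeta).
\end{equation}

\smallskip
\emph{Step 2: a trace.} Since $S$ is a closed submanifold of the Stein manifold $X$, it has a Stein neighborhood $X'$ with a holomorphic retraction onto $S$. Let
$$
\mathcal R=\bigoplus_{d\in\Z}\cO^{an}(X')\,x^d .
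$$
The star product and the operators $\fS_0,\fS_1$ extend to $\mathcal R\hb$. For $f\in\mathcal R\hb$ with degree zero component $f_0$, put
$$
\Tr f=\int_{\zeta_0}^{\zeta_0+\omega}\varphi(f_0)\,d\zeta\in\C\hb .
$$
The integral is taken along $\gamma$, with Taylor expansion in the upper limit. Clearly $\Tr1=\omega$.

Let $f,g$ have degrees $d$ and $-d$, and write $\varphi(f)=f_1(\zeta)e^{dt}$ and $\varphi(g)=g_1(\zeta)e^{-dt}$. By \eqref{eq:moyal},
$$
\varphi(f\star g)=(f_1g_1)(\zeta+\tfrac{d\tau}2),\qquad \varphi(g\star f)=(f_1g_1)(\zeta-\tfrac{d\tau}2).
$$
These are translates of each other, and they are $\omega$-periodic by \eqref{eq:periodic}. So $\Tr$ vanishes on $\star$-commutators.

Put $\Tr'=\Tr\circ\,\fS_0^{-1}$. Since $\fS_1(f,x_\alpha)=f\,dx_\alpha+O(\hbar)$, every $1$-form $\vartheta$ with coefficients in $\mathcal R\hb$ can be written as $\sum_\alpha\fS_1(f_\alpha,x_\alpha)$. The first identity in \eqref{eq:chains} then gives $\hbar\Tr'(\partial\vartheta)=0$. Hence
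\begin{equation}\label{eq:ptrace}
\Tr'(\partial\vartheta)=0 .
\end{equation}

\smallskip
\emph{Step 3: a commutator.} Pull $\beta$ back to $X'$ by the retraction, and let $y$ be a multivalued primitive. Put $s=\log x$. All derivatives of positive order of $s$ and $y$ lie in $\mathcal R$. So $[s,y]_\star$ is a single-valued element of $\mathcal R\hb$ of degree zero.

Along $\gamma$ we have $\varphi(y)=y_1(\zeta)$ and $\varphi(s)=t+s_1(\zeta)$ for some series $y_1,s_1$. Thus $\varphi([s,y]_\star)=\tau\,y_1'(\zeta)$. Continuation around the loop adds the constant $\oint_\gamma\beta$ to $y$. By \eqref{eq:periodic} and $\varphi(1)=1$, we get
\begin{equation}\label{eq:first}
\Tr[s,y]_\star=\tau\big(y_1(\zeta_0+\omega)-y_1(\zeta_0)\big)=\tau\oint_\gamma\beta .
\end{equation}

\smallskip
\emph{Step 4: the same commutator, by formality.} The series $\rho=\fS_0(1)$ lies in $\C\hb$, because $d\rho=\fS_1(1,1)=0$. Hence $\fS_0(y)=\rho y+g$ with $g\in\mathcal R\hb$.

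By the second identity in \eqref{eq:chains}, every term of $\fS_1(s,y)$ differentiates $y$. The terms that do not differentiate $s$ add up to $s\,\fS_1(1,y)=s\,d\fS_0(y)$. Therefore
$$
\fS_1(s,y)=s\,d(\rho y+g)+\vartheta,
$$
where $\vartheta$ has coefficients in $\mathcal R\hb$. Apply $\hbar\partial$ and use $\{s,g\}=-\partial(g\,ds)$. This gives
$$
\fS_0([s,y]_\star)=\hbar\rho\,\{s,y\}+\hbar\,\partial(\vartheta-g\,ds).
$$
By \eqref{eq:ptrace},
\begin{equation}\label{eq:second}
\Tr[s,y]_\star=\hbar\rho\Tr'\{s,y\}.
\end{equation}

\smallskip
\emph{Step 5: replacing $\{s,y\}$ by $\kappa$.} Let $J$ be the ideal sheaf of $S$ in $X'$. By Lemma \ref{lem:char} and Definition \ref{def:expanding}, $\{s,y\}-\kappa$ is a section of $J$. The vector field $\{y,-\}$ on $X'$ vanishes on $S$. So it acts $\cO_S$-linearly on each $J^i/J^{i+1}$, and for $i\ge1$ its eigenvalues there are positive. It is therefore invertible on $J/J^M$ for every $M$. As $X'$ is Stein, there is a function $f_M$ on $X'$ with
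$$
\{s,y\}-\kappa\equiv\{y,f_M\}=-\partial(f_M\,dy)\pmod{J^M}.
$$
Modulo any given power of $\hbar$, the functional $\Tr'$ depends only on a finite jet along the loop. So it kills the sections of $J^M$ for $M$ large. Together with \eqref{eq:ptrace}, this gives $\Tr'\{s,y\}=\kappa\Tr'1$.

Finally $\rho\Tr'1=\Tr'\fS_0(1)=\Tr1=\omega$. So \eqref{eq:second} reads $\Tr[s,y]_\star=\hbar\kappa\omega$. Comparison with \eqref{eq:first} finishes the proof.
\end{proof}

\section{Quantization of the elliptic brackets}\label{sect:quant}

\subsection{The relations}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $\eta_0$ be as in Corollary \ref{cor:family}, and put $\pi=\pi_{\eta_0}$. The algebras $Q_{n,k}(\eta,\tau)$ form a flat $\Gamma$-invariant deformation of $A$ over $\C[\![\eta-\eta_0,\tau]\!]$. By Theorem \ref{thm:formality}(1), this deformation is the quantization of a unique quadratic bracket $\varpi$, which is $\Gamma$-invariant.

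Modulo $\tau$ the algebra is $A$, so $\tau$ divides $\varpi$. Comparing commutators gives $\varpi/\tau\equiv\pi_\eta$ modulo $\tau$. By Corollary \ref{cor:family},
$$
\varpi=\tau\,t\,\pi_{\eta'},\qquad t\equiv1,\quad\eta'\equiv\eta\pmod\tau .
$$
The formal substitution $(\eta,\tau)\mapsto(\eta',\tau t)$ is invertible. Solving $\eta'=\eta_0$ and $\tau t=\hbar$, we obtain
$$
A_\hbar=Q_{n,k}\big(\eta(\hbar),\tau(\hbar)\big),\qquad \eta(\hbar)=\eta_0+O(\hbar),\quad\tau(\hbar)=\hbar+O(\hbar^2),
$$
as algebras with the given generators.

Take $w_\alpha$ and $\mathbf m$ from Theorem \ref{thm:CKS}(2). Put $W_\alpha(\zeta)=w_\alpha(\zeta\mathbf m)$, with $\eta=\eta(\hbar)$. By \eqref{eq:moyal}, hypothesis (1) of Theorem \ref{thm:period} holds with $\tau=\tau(\hbar)$. Since $\mathbf m$ is integral, hypothesis (2) holds both for $\omega=1$ and for $\omega=\eta(\hbar)$. At $\hbar=0$ the $W_\alpha$ map $\C/\Lambda$ finitely onto a curve $C\subset\PP$.

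We check that a general point $\ell$ of $C$ is unstable. The map $\psi:\C^2\to V$ with components $W_\alpha e^t|_{\hbar=0}$ is Poisson for the bracket $\{t,\zeta\}=1$. So for functions $f,g$ on $\PP$ and a linear form $x$,
$$
\psi^*\{f,g\}=0,\qquad \psi^*\{\log x,f\}=\partial_\zeta\psi^*f .
$$
The first identity says that $\fg_\ell=T_\ell^*\PP$. By the second and Lemma \ref{lem:char}, some $h\in\fg_\ell$ has $\tr(\ad h)\ne0$. By Lemma \ref{lem:char} again, every Casimir of positive degree vanishes at $\ell$. So $\ell$ is unstable, by Proposition \ref{prop:casimir}.

Consider the HN stratum that contains the general point of $C$. By Lemma \ref{lem:HN}, it carries an expanding form $\beta$ with $\kappa>0$. Choose an affine open set $X$ that meets $C$, avoids a hyperplane, and intersects the stratum in a closed subset $S$. All but finitely many points of $C$ lie in $S$. So there are paths $\gamma$ and $\gamma'$ as in Theorem \ref{thm:period} for the two values of $\omega$. The theorem gives
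$$
\tau(\hbar)\oint_{\gamma}\beta=\hbar\kappa,\qquad
\tau(\hbar)\oint_{\gamma'}\beta=\hbar\kappa\,\eta(\hbar).
$$
By the first identity, $\tau(\hbar)$ is a constant multiple of $\hbar$, and hence $\tau(\hbar)=\hbar$. By the second, $\eta(\hbar)$ is constant, and hence $\eta(\hbar)=\eta_0$.

This proves the relations for $\eta$ outside a discrete set. After multiplication by $\hbar$ they are identities between power series whose coefficients are holomorphic in $\eta$, so they hold for all $\eta$. They give a surjection $Q_{n,k}(\eta,\hbar)\to A_\hbar$. In each degree both sides are free $\C\hb$-modules of the same finite rank, so it is an isomorphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cubic}]
The bracket $q_{3,1}(\eta)$ is unimodular and $\Gamma$-invariant, so it comes from a cubic $f$ in the Hesse pencil. Its zero locus in $\PP$ is $\{f=0\}$. This contains the elliptic curve $C$ of the preceding proof, so $C=\{f=0\}$ is smooth. Thus $f$ and $\He(f)$ span the pencil. By $\Gamma$-invariance, the relations of $Q_{3,1}(\eta,\tau)$ have the form
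$$
\alpha\,[x_{i+1},x_{i+2}]=\Sym\frac{\partial g}{\partial x_i},\qquad g=\lambda f+\mu\He(f).
$$
Here $\tau\mapsto(\alpha:\lambda:\mu)$ is a holomorphic map on $\C/\Lambda$ that sends $0$ to $(1:0:0)$.

Evaluated at $(v,v')\in V\times V$, the relations read $\alpha\,v\times v'=\frac12g''(v)v'$. The determinant of this linear system in $v'$ is $3(\He(g)-\alpha^2g)(v)$. It vanishes on $C$, by Theorem \ref{thm:CKS}(2). So \eqref{eq:hesse} gives
$$
\alpha^2\mu=\lambda^3-\tfrac14g_2\lambda\mu^2-\tfrac14g_3\mu^3 .
$$
This curve is smooth, since $f$ is. A holomorphic map of elliptic curves that preserves the origins is linear. Hence $(\alpha:\lambda:\mu)=(-\frac12\wp'(s\tau):\wp(s\tau):1)$ for a constant $s$. The semiclassical limit of these relations is the bracket of $sf$, so $s=1$.

By Theorem \ref{thm:main}, the asserted relations hold for these $f$. They are equivariant under $\mathrm{SL}(V)$ and under $(f,\hbar)\mapsto(sf,\hbar/s)$, so they hold for a Zariski dense set of cubics. Each coefficient of their expansion in $\hbar$ is polynomial in $f$, so they hold for all cubics. After multiplication by $\sigma(\hbar)^3$ they reduce modulo $\hbar$ to multiples of the commutators, and so they are defining relations. The functions $\sigma^3$, $\sigma^3\wp$ and $\sigma^3\wp'$ are entire in $(\hbar,g_2,g_3)$.
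\end{proof}

\subsection{The center and the Hochschild cohomology}

Fix $\eta$, and let $\mathbb K$ be the field of meromorphic functions of $\tau\in\C$. The relations \eqref{eq:rel} define a $\mathbb K$-algebra $Q_{\mathbb K}$. Laurent expansion at $0$ embeds $\mathbb K$ in $\C(\!(\hbar)\!)$, and Theorem \ref{thm:main} says that
\begin{equation}\label{eq:generic}
Q_{\mathbb K}\otimes_{\mathbb K}\C(\!(\hbar)\!)=A_\hbar[\hbar^{-1}].
\end{equation}
A matrix over $\mathbb K$ keeps its rank at all $\tau$ outside a discrete set. So countably many rank conditions that hold over $\mathbb K$ also hold at all but countably many $\tau$.

\begin{proof}[Proof of Theorem \ref{thm:center}]
By Theorem \ref{thm:formality}(2) in degree zero, the Casimirs $\Theta_1,\dots,\Theta_c$ of Proposition \ref{prop:casimir} lift to central elements of $A_\hbar$ of degree $m$. The lifts are algebraically independent, because their reductions are. The leading coefficient in $\hbar$ of any central element is a Casimir. By successive approximation in each degree, the lifts generate the center over $\C\hb$.

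Centers commute with field extension. By \eqref{eq:generic}, the center $Z$ of $Q_{\mathbb K}$ lies in degrees divisible by $m$, has $\dim Z_m=c$, and each map $S^jZ_m\to Z_{jm}$ is bijective. These are countably many rank conditions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HH}]
We first compute $\HP^\bullet(A)$. The only polyvector fields of weight at most $-n$ are the multiples of $\partial_0\wedge\dots\wedge\partial_{n-1}$, which gives the assertion in those weights. For $d>-n$, Proposition \ref{prop:local} lets us replace $V$ by $V^{ss}=\{\Theta\ne0\}$.

The map $\mathsf M\times\C^*\to V^{ss}$, $(v,t)\mapsto tv$, is the quotient by a free action of $\Z/n$. The function $t$ is a Casimir and $\pi$ is invariant under dilations. So $\pi$ lifts to the product of a bracket on $\mathsf M$ and the zero bracket on $\C^*$. The affine variety $\mathsf M$ is \'etale over the open leaf $\PP^{ss}$, so it is symplectic, and its Poisson complex is its de Rham complex. With $\epsilon=t\partial_t$, we get
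$$
\HP^\bullet(V^{ss})=\big(H^\bullet(\mathsf M)\otimes\C[t^{\pm1}]\otimes\Lambda(\epsilon)\big)^{\Z/n}.
$$
The part of weight $d$ is $t^d\big(H^\bullet(\mathsf M)_d\oplus H^{\bullet-1}(\mathsf M)_d\,\epsilon\big)$.

The Batalin--Vilkovisky operator on $\HP^\bullet(A)$ is the divergence for the constant volume form. By unimodularity and homogeneity, this form is a constant multiple of $t^{n-1}dt$ times the Liouville form of $\mathsf M$. On the de Rham complex of $\mathsf M$, the Liouville divergence becomes $\pm[\iota_\pi,d]$, which sends closed forms to exact forms. Only the factor $\C^*$ contributes in cohomology, and there $\mathrm{div}(t^d\epsilon)=(n+d)t^d$.

By Theorem \ref{thm:formality}(2), $\HH^j(A_\hbar[\hbar^{-1}])_d\cong\HP^j(A)_d\otimes\C(\!(\hbar)\!)$. Since $\pi$ is unimodular and quadratic, this isomorphism respects the Batalin--Vilkovisky structures \cite[Theorem 1.5]{CCEY}. This proves the theorem over $\C(\!(\hbar)\!)$.

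For $\tau$ of infinite order, $Q=Q_{n,k}(\eta,\tau)$ is Koszul by Theorem \ref{thm:CKS}(1). So $\HH^\bullet(Q)_d$ is the cohomology of a finite complex with terms $Q_{d+j}\otimes Q^!_j$, where $Q^!$ is the Koszul dual. The same is true of $Q_{\mathbb K}$. The dimensions of all these groups are given by countably many rank conditions, and the theorem follows from \eqref{eq:generic}.
\end{proof}

\subsection{Remaining questions}

The last argument shows, for every $c$ and all but countably many $\tau$, that $\HH^j(Q_{n,k}(\eta,\tau))_d$ and $\HP^j(A)_d$ have the same dimension. It does not identify the exceptional set. One expects Theorems \ref{thm:center} and \ref{thm:HH} to hold for every $\tau$ of infinite order, and we have not proved this.

We have also not decided whether quantization is entire for an arbitrary quadratic bracket. Theorem \ref{thm:period} gives one exact relation between the classical and quantum parameters for each loop to which it applies. For the elliptic brackets two loops are enough. It would be useful to know for which other families these relations determine the quantization.

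\end{document}
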